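\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\newcommand{\M}{\hat M}
\newcommand{\K}{\mathcal K}
\newcommand{\Lz}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\cond}[1]{\medskip\noindent\textbf{#1}\par\nopagebreak}

\title{Sharp mixing rates for the cardioid and for billiards with absolutely focusing walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the rate of mixing of the cardioid billiard. We do the same for planar billiards bounded by dispersing arcs and absolutely focusing arcs of arbitrary shape, under a strict form of the classical separation condition. Correlations of H\"older observables are $O(n^{-2})$. This rate is attained, with an explicit constant determined by the Lazutkin lengths of the focusing arcs. Birkhoff sums satisfy the central limit theorem and an almost sure invariance principle. The proof constructs a Young tower with exponential tails for a first return map.
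\end{abstract}

\section{Introduction}

This paper studies the statistical properties of chaotic billiards whose focusing walls are not circular. The best known example is the cardioid, a standard model of classical and quantum chaos \cite{Ro,BD}.

Bunimovich \cite{Bu74} discovered that circular focusing walls can produce hyperbolicity. Wojtkowski \cite{Wo} extended this to a large class of curves, including the cardioid. Markarian \cite{Ma88}, Donnay \cite{Do} and Bunimovich \cite{Bu92} enlarged the class to the absolutely focusing arcs, which include all sufficiently short arcs of positive curvature. Ergodicity and the Bernoulli property of such billiards were studied in \cite{Sz,Ma93,LW,DM}.

The quantitative theory has remained much narrower. It rests on Young towers \cite{Y98,Y99,Ch} and on the scheme of Markarian \cite{Ma04} and Chernov and Zhang \cite{CZ05,CZ08}, in which a first return map is modelled by a tower with exponential tails. Given such a Chernov-Markarian-Zhang (CMZ) structure, one obtains upper bounds on correlations \cite{KKM}, lower bounds \cite{BMT} and invariance principles \cite{CDKM}. B\'alint and Kom\'alovics \cite{BK} removed the logarithmic losses from these bounds, and found the order $n^{-2}$ for Bunimovich's flowers. Every focusing wall treated in these works is an arc of a circle, as are the walls in the recent work \cite{FH} on ergodicity. As far as we know, no mixing rate and no central limit theorem has been proved for any other focusing wall. The missing ingredient is the CMZ structure itself.

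Our main goal is to \textit{construct this structure for general absolutely focusing walls and for the cardioid, and to determine its tail exactly}. It follows that correlations are $O(n^{-2})$. For H\"older observables $v,w$ that vanish near tangential collisions with the focusing walls, we obtain
\begin{equation}\label{K}
n^2\,C_T(v,w,n)\longrightarrow \K\int v\,d\mu\int w\,d\mu,\qquad
\K=\frac1{24|\partial Q|}\sum_{\Gamma}\Lz_\Gamma^3 .
\end{equation}
The sum is over the focusing arcs of the table $Q$, and $\Lz_\Gamma=\int_\Gamma\kappa^{2/3}ds$, where $\kappa$ is the curvature. Three features deserve comment.

\textit{Whispering galleries.} In a circle the angle of reflection is conserved, so a long series of reflections is explicit. In general we need two derivatives of such a series, uniformly in its length. We use Lazutkin's coordinates \cite{La}, as Donnay \cite{Do} did for the first derivative. In the cardioid every long series begins and ends near a point of infinite curvature, and this requires a separate analysis.

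\textit{Corners.} We make no genericity or complexity assumption. For dispersing tables such an assumption was removed by De Simoi and T\'oth \cite{DT}. We follow them in separating the regular branches from the strongly expanding ones, but we count the regular branches by a different argument, based on invertibility.

\textit{Scope.} We exclude flat sides, tangential junctions with focusing arcs and, apart from the cardioid, cusps and focusing arcs that turn by $\pi$ or more. In particular, elliptical stadia are not covered. Ergodicity is not assumed. We prove it by the Hopf-Sinai method, so that our conditions need not be matched with those of \cite{DM}.

Section~\ref{s:cond} lists the conditions on the table. Section~\ref{s:main} states and proves the main theorem, using six properties of a first return map. Section~\ref{s:cor} derives the statistical consequences, and Section~\ref{s:ex} gives examples. The six properties are proved in the Appendix.

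We write $a\ll b$ or $a=O(b)$ if $|a|\le Cb$ with a uniform constant $C$, and $a\asymp b$ if $a\ll b\ll a$. The letters $C$, $c>0$ and $\vartheta<1$ denote constants that may change from line to line.

\section{Conditions}\label{s:cond}

Let $Q\subset\mathbb R^2$ be a bounded domain whose boundary is a finite union of compact arcs, oriented with $Q$ on the left. We parametrize each arc by the angle $\psi$ of its tangent, so that $dq/d\psi=\rho(\psi)(\cos\psi,\sin\psi)$. The arc is \emph{focusing} if $\rho>0$ and \emph{dispersing} if $\rho<0$. A collision is a pair $(\psi,\theta)$, where $\theta\in[0,\pi]$ is the angle between the tangent and the outgoing velocity. The phase space $M$ is the disjoint union of the resulting rectangles. The billiard map $T$ preserves the probability measure $d\mu=\sin\theta\,ds\,d\theta/(2|\partial Q|)$.

A \emph{beam} is an infinitesimal family of lines around a trajectory. At a collision, $l^-$ is the signed distance from the focal point of the incoming beam to the collision point. Likewise, $l^+$ is the signed distance from the collision point to the focal point of the outgoing beam. A parallel incoming beam has $l^-=\infty$.

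\cond{(C1) Shape of the table}
The boundary consists of disjoint simple closed curves. Each arc is $C^\infty$ with non-vanishing curvature, and all interior angles lie in $(0,2\pi)$. There is at least one focusing arc. Each focusing arc turns by less than $\pi$, and its convex hull lies in $\overline Q$ and meets $\partial Q$ only along the arc.

\cond{(C2) Absolute focusing}
Call a sequence of consecutive non-tangential reflections in a closed focusing arc a \emph{passage} if its incoming line is a limit of lines crossing the chord of the arc inwards, and its outgoing line is a limit of lines crossing it outwards.

We assume that there is a continuous function $\ell:M\to[0,\infty)$, zero on the dispersing arcs, with the following property. Put $\ell^+=\ell(\psi,\theta)$ and $\ell^-=\ell(\psi,\pi-\theta)$. In every passage, a beam with $\ell^-<l^-\le\infty$ at the first collision focuses strictly between any two consecutive collisions, and has $0<l^+\le\ell^+$ at the last one.

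\cond{(C3) Separation}
Consider a segment of length $\tau>0$ in $\overline Q$ that joins two different arcs, at least one of them focusing. Suppose that at each end it lies on the inner side of the arc, possibly tangentially. We assume that, for a constant $\delta>0$,
\begin{equation}\label{gap}
\tau\ge\ell^++\ell^-+2\delta ,
\end{equation}
where $\ell^+$ is taken at the start of the segment and $\ell^-$ at its end.

\cond{The cardioid}
The cardioid is the table bounded by the single arc
\[
q(\psi)=2\sin^2(\psi/3)\,e^{2i\psi/3},\qquad \rho(\psi)=\tfrac43\sin(\psi/3),\qquad 0\le\psi\le3\pi .
\]
It has a cusp of interior angle $2\pi$, where the curvature is unbounded, so it does not satisfy (C1). For this table we put $\ell=\rho\sin\theta$.

\section{The main result}\label{s:main}

\subsection{Necessary definitions}

\textbf{The first return map.} By (C3), a corner with angle less than $\pi$ joins two dispersing arcs. At each such corner we cut off two short arcs and call their union a \emph{wedge}. We cut the rest of the dispersing boundary into arcs that turn by less than $\pi$. These arcs, the wedges and the focusing arcs are the \emph{mirrors}.

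A free flight is \emph{internal} if it joins a mirror to itself. In the cardioid, a flight is internal if it changes $\psi$ by at most a small constant $\psi_*$. Let $\M\subset M$ be the set of collisions that end a non-internal flight, and let $R$ be the first return time to $\M$. For $x\in\M$ the collisions $x,\dots,T^{R(x)-1}x$ form a \emph{series}.

An oriented line has a direction $\phi$ and a signed distance $p=\langle q,(\sin\phi,-\cos\phi)\rangle$ from the origin, where $q$ is any of its points. For a line leaving a collision we take the real lift $\phi=\psi+\theta$. The \emph{chart} of an arc is the set of lines that leave an interior point of the arc transversally and do not meet its mirror again. For the cardioid we forbid only meetings within $\psi$-distance $\psi_*$.

Let $X$ be the disjoint union of the charts. Closures are taken chart by chart. Replacing a collision by the flight that arrives at it identifies $\M$ with $X$ up to a null set. The first return map becomes a map $F:X\to X$ preserving the normalized area $\hat\mu$.

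\medskip\noindent
\textbf{Towers.} Let $\mathcal I$ be a countable alphabet, and let $\nu$ be a shift-invariant probability measure on $\mathcal I^{\mathbb Z}$ whose one-sided factor is a full-branch Gibbs-Markov map. Let $h=h(\omega_0)\ge1$ be an integer-valued function with finite mean $\bar h$. The tower $\Delta=\{(\omega,l):0\le l<h(\omega_0)\}$ carries the usual tower map and the invariant measure $\bar h^{-1}\nu\times\text{counting}$. Put $s(\omega,\omega')=\min\{|i|:\omega_i\ne\omega'_i\}$.

\begin{definition}
A \emph{CMZ structure} for $T$ over $\M$ is such a tower, together with a measure-preserving semiconjugacy $\pi:\Delta\to M$ defined almost everywhere, such that
\begin{itemize}
\item $d(\pi(\omega,l),\pi(\omega',l))\ll\vartheta^{s(\omega,\omega')}$;
\item the set of levels $l$ with $\pi(\omega,l)\in\M$ contains $0$ and depends only on $\omega_0$, and its cardinality $r(\omega_0)$ has an exponential tail.
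\end{itemize}
\end{definition}

\subsection{Statement of the main result}

\begin{theorem}\label{main}
Suppose that $Q$ satisfies (C1)-(C3) or is the cardioid. Then:
\begin{itemize}
\item[(a)] every power of $T$ is ergodic;
\item[(b)] $T$ has a CMZ structure over $\M$;
\item[(c)] this structure satisfies $\nu(h>n)\sim2\bar h\,\K\,n^{-3}$, with $\K$ as in \eqref{K}.
\end{itemize}
\end{theorem}

\subsection{Some properties of the first return map}

Slope always means $dp/d\phi$, and lengths $|\cdot|$ on graphs $p=H(\phi)$ are measured by $\phi$.

\begin{proposition}\label{props}
Under the assumptions of Theorem~\ref{main}, and after decreasing $\delta$, properties (P1)-(P6) below hold.
\end{proposition}

\cond{(P1) Cells}
Each chart is a bounded set $\{\phi\in I,\ p_-(\phi)<p<p_+(\phi)\}$, where $I$ is an interval and $p_-<p_+$ are Lipschitz. There are countably many disjoint open \emph{cells} $X_a\subset X$ with disjoint images. Each cell, and each image, lies in one chart. On $X_a$ the return time is constant, and $F$ agrees with a smooth map $F_a$ of Jacobian $1$ defined near $\overline{X_a}$.

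\cond{(P2) Cones}
There are a continuous function $\sigma$ on $\overline X$ and a constant $L$, which may be taken as large as we like. A direction is called \emph{stable} if its slope is finite and greater than $\sigma+\delta$. At every point of $\overline{X_a}$, the derivative $DF_a$ maps each non-stable direction to a direction with slope in $[-L,\sigma]$.

\cond{(P3) Singularities}
Near any $x\in\overline{X_a}$, the cell is defined by finitely many inequalities $c>0$, where $c$ is $C^1$, $c(x)=0$ and $dc(x)\ne0$. For each of them, the direction $\xi=\ker dc(x)$ satisfies the following.
\begin{itemize}
\item[(i)] Either $\xi$ is stable, or $c>0$ throughout $X$ near $x$.
\item[(ii)] Either $DF_a\xi$ is non-stable, or $c\circ F_a^{-1}>0$ throughout $X$ near $F_ax$.
\item[(iii)] If $F_ax\in\overline{X_b}$, then $DF_b\,DF_a\xi$ is non-stable.
\end{itemize}
Moreover, $X\setminus\bigcup X_a$ is covered by countably many stable curves, and $X\setminus\bigcup FX_a$ by countably many non-stable curves.

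\cond{(P4) Regularity}
Call a $C^1$ graph in $X$ \emph{admissible} if its slope lies in $[-L-1,\sigma+\delta/2]$. Let $\Lambda=|d(\phi\circ F)/d\phi|$ be the expansion along it. An admissible graph has a uniformly bounded number of components in each cell. There are numbers $\Lambda_a\ge1$ with $\sum_a\Lambda_a^{-3/4}<\infty$ such that $\Lambda\asymp\Lambda_a$ in $X_a$. On $X_a$, each collision of the series has derivative $O(\Lambda_a)$, and $\|D^2(\phi\circ F)\|\ll\Lambda_a^3$. If an admissible graph in $X_a$ has $|H''|\le B$, and $\tilde H$ describes its image, then
\[
|\tilde H''|\le|H''|\Lambda^{-3}+C,\qquad
|\log\Lambda(x)-\log\Lambda(y)|\le C_B\,|\phi(Fx)-\phi(Fy)|^{1/3}.
\]

\cond{(P5) Cost of the cuts}
Let $W$ be admissible. Suppose that a component of $W\cap X_a$ ends on a zero curve from (P3), with unit tangent $\xi$. The \emph{cost} of this end is $|d(\phi\circ F_a)\xi|/\Lambda_a$, maximized over such curves. The sum of all costs along $W$ is uniformly bounded.

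\cond{(P6) Long series}
We have $\mu(\M\cap\{R>n\})\sim2\K n^{-3}$, and $R$ takes two consecutive values on sets of positive measure. Let $\beta=3/4$ for the cardioid and $\beta=1$ otherwise. The set $\{R>n\}$ is covered by boundedly many discs of radius $O(n^{-\beta})$. For admissible $W$,
\[
\sum_{a:\,R|_{X_a}>n}\Lambda_a^{-1}\ll n^{-\beta},\qquad |W\cap\{R>n\}|\ll n^{\beta-3}.
\]

The proposition is proved in the Appendix. By time reversal it also holds for $F^{-1}$, with charts labelled by the arc on which a flight ends.

\subsection{Proof of Theorem~\ref{main}}

Use the coordinates $d\phi$ and $(\sigma+\delta)d\phi-dp$ on tangent vectors. By (P2), $DF$ is then a matrix of determinant $1$ whose entries have a common sign. The ratio of its off-diagonal product to its diagonal product is bounded below. Hence the diagonal product is at least some $\lambda^2>1$, and $DF$ multiplies the product of the two coordinates of a non-stable vector by at least $\lambda^2$. Along admissible graphs this gives
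\[
\Lambda^2\,(\sigma+\delta-\tilde H')\ge\lambda^2(\sigma+\delta-H').
\]
In particular, the expansion of $F^n$ satisfies $\Lambda^{(n)}\gg\lambda^n$.

Call an admissible graph \emph{standard} if $H'\le\sigma+\delta/4$, the function $H'$ is Lipschitz, and $|H''|\le B(\sigma+\delta-H')^{3/2}$. For a large fixed $B$, (P4) and the last display show that standard curves are mapped to unions of standard curves. All iterates have uniformly bounded, H\"older distortion along them.

For a word $\mathbf a=a_0\dots a_{n-1}$, let $X_{\mathbf a}=\bigcap_jF^{-j}X_{a_j}$ be its cylinder. The \emph{$n$-components} of $W$ are the components $V$ of the sets $W\cap X_{\mathbf a}$. Put
\[
\Lambda_V=\inf_V\Lambda^{(n)},\qquad Z_n(W)=\sum_V\Lambda_V^{-1}.
\]

\begin{lemma}[Growth Lemma]\label{growth}
For standard curves, $Z_n(W)\ll\vartheta^n+|W|$.
\end{lemma}

\begin{proof}
It suffices to find $N$ with $Z_N(W)\le\frac12$ for all sufficiently short $W$. Indeed, subdivision then gives $Z_N(W)\le\frac12+C|W|$ for all $W$, and bounded distortion gives $Z_{n+N}\le\frac12Z_n+C|W|$.

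We use two observations. By (P4), $Z_n$ is bounded for fixed $n$, and the words outside a suitable finite set contribute as little as we like, uniformly in $W$. By (P3)(i), a sufficiently short curve has at most one component in a given cylinder.

Fix a large $m$ and a finite set $\mathcal B$ of words of length $m$ such that the other words contribute at most $\frac14$ to $Z_m$. Call $W$ \emph{bad} if $Z_m(W)>\frac12$.

\emph{Step 1: bad curves can shrink only to finitely many points.}
Let $S_a$ be the closure of $X\cap\partial X_a$. Locally it lies in finitely many stable zero curves. For $\mathbf b\in\mathcal B$ and $y\in\overline{X_{\mathbf b}}$, let $y_j$ be the iterates of $y$ under the branches of $\mathbf b$. Let $P$ be the set of $y$ for which, for some $\mathbf b$, we have $y_j\in S_{b_j}$ and $y_l\in S_{b_l}$ with $l\ge j+2$. By (P3)(iii) and (P2), these two conditions place $y$ on two transversal curves. By compactness, $P$ is finite.

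Say that an $m$-component is \emph{cut at step $l$} if the $l$-component containing it differs from the $(l+1)$-component containing it. A curve that is never cut has $Z_m\ll\lambda^{-m}$, so it is not bad. Let $j$ be the first step at which a bad curve is cut. Suppose that no component with word in $\mathcal B$ were cut at a step $l\ge j+2$. These components would contribute at most $C\lambda^{-m}\sup Z_2\le\frac14$, which is impossible. So some component with word in $\mathcal B$ is cut at steps $j$ and $l\ge j+2$. Passing to the limit, any point to which bad curves shrink belongs to $P$.

\emph{Step 2: few components have bad images.}
For $y\in P$, $\mathbf b\in\mathcal B$ with $y\in\overline{X_{\mathbf b}}$, and $j<m$, consider the stable zero curves of $X_{b_j}$ at $y_j$. Split each of them into three parts: the point $y_j$ and two open halves. Let $K$ be the number of quadruples $(y,\mathbf b,j,\text{part})$.

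We claim that, given a finite set of words of length $n\ge1$, every sufficiently short curve has at most $K$ components with these words and with bad $F^n$-image. Note that $K$ depends neither on $n$ nor on the set of words.

Otherwise there are curves $W_i$ shrinking to a point, and $K+1$ distinct words $\mathbf a$, such that each $F^n(W_i\cap X_{\mathbf a})$ is bad. Pass to a subsequence. By Step 1, each of these images shrinks to some $y\in P$, and is first cut at some step $j$ along some $\mathbf b\in\mathcal B$. Hence the set
\[
G_{\mathbf a}=F^{n+j}X_{\mathbf ab_0\dots b_{j-1}}\subset X
\]
contains points $z_i\to y_j$ that lie in one fixed part. Two words $\mathbf a\ne\mathbf a'$ must share a quadruple.

Push forward to $y_j$ the inequalities that define the cylinder near $\lim W_i$. By (P3)(ii), (P3)(iii) and (P2), each of them either holds throughout $X$ near $y_j$ or has a non-stable zero curve. In the second case its sign is constant on our part near $y_j$, because the part lies on a stable curve. Therefore $G_{\mathbf a}$ contains every point of the part that lies in $X$ and is close to $y_j$. It thus meets $G_{\mathbf a'}$. This contradicts the injectivity of $F$.

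\emph{Step 3: conclusion.}
Given a finite set of symbols, let $Z'_n$ be the contribution of the words in these symbols. Fix an integer $i_0$. By Step 2, all sufficiently short curves satisfy
\[
Z'_{(i+1)m}\le\tfrac12Z'_{im}+CK\lambda^{-im}\sup Z_m\qquad(1\le i<i_0).
\]
The constants do not depend on $i_0$ or on the set of symbols. First choose $i_0$ so that this recursion forces $Z'_N\le\frac14$ for $N=i_0m$. Then choose the set of symbols so that $Z_N-Z'_N\le\frac14$.
\end{proof}

\textbf{Holonomy.} A \emph{strip of thickness $\eta$} is a $C^1$ family of admissible graphs $W_s=\{p=H_s(\phi)\}$, $0\le s\le1$, over a common compact interval. We require that $W_0$ is standard, each $H_s'$ is Lipschitz, and $|\partial_sH_s|\le\eta$. Consider two standard graphs in one chart, over the same interval and at a small distance $\eta$. By (P1), linear interpolation joins them by such a strip. We use two facts.
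\begin{itemize}
\item[(S1)] By (P3)(i), the set of $(\phi,s)$ whose point lies in $X_a$ is locally of the form $\max_iu_i(s)<\phi<\min_iv_i(s)$, with $u_i',v_i'=O(\eta)$. So components of $W_s\cap X_a$ neither split nor merge as $s$ varies, and their ends move with speed $O(\eta)$. The level curves of $\phi\circ F$ are stable, so they also cross the strip with speed $O(\eta)$.
\item[(S2)] If $F^n$ maps a part of the strip to a strip, then $\partial_sH_s$ is divided by $\Lambda^{(n)}$, because area is preserved. The new thickness is therefore at most $\eta_n=C\eta\lambda^{-n}$.
\end{itemize}

Let $W$ be a compact standard curve, let $\e>0$, and put $\e_n=\e\lambda^{-n/8}$. We define sets $\Omega_n\subset W$, each a finite union of closed intervals called \emph{pieces}. Start with $\Omega_0=W$. Given a piece $I$ of $\Omega_n$, split $F^nI$ into its components in the cells, and delete a segment of length $\e_n$ from both ends of each. The preimages of the remaining intervals are the pieces of $\Omega_{n+1}$.

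A component in $X_a$ has length $O(\Lambda_a^{-1})$, so only cells with $\Lambda_a\ll1/\e_n$ survive this step. Each $n$-component contains at most one piece of $\Omega_n$. Let $\Omega=\bigcap\Omega_n$.

\begin{lemma}\label{hol}
We have $|W\setminus\Omega|\ll\e^{1/4}$. There are constants $c,q>0$, independent of $W$ and $\e$, with the following property. If $W=W_0$ belongs to a strip of thickness $\eta\le c\e$, there are injections $\Theta_s:\Omega\to W_s$ such that:
\begin{itemize}
\item[(a)] $x$ and $\Theta_sx$ visit the same cells, and during the $n$th series their distances in $X$ and in $M$ are $O(\lambda^{-n/2})$;
\item[(b)] $\Theta_s$ has a Jacobian $J$ with $|\log J|\le C'$, and $|\log J(x)-\log J(y)|\le C'\vartheta^n$ if $x,y$ lie in the same piece of $\Omega_n$;
\item[(c)] the components $g$ of $W_s\setminus\Theta_s\Omega$ satisfy $\sum|g|^{1-q}\le C'$.
\end{itemize}
Here $C'$ depends only on $\e$ and on the Lipschitz constant of $H'_s$.
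\end{lemma}

\begin{proof}
For $0\le q<\frac14$, the segments $g\subset W$ deleted from $\Omega_n$ satisfy
\[
\sum|g|^{1-q}\ll\sum_V\Lambda_V^{q-1}\sum_a\min(\e_n,\Lambda_a^{-1})^{1-q}
\ll\e_n^{1/4-q}\,C^{4qn},
\]
where $V$ runs over the $n$-components. For the second inequality we used (P4), and H\"older's inequality between $Z_n\ll1$ and $\sum_V\Lambda_V^{-3/4}\le C^n$. Taking $q=0$ proves the first claim. For small $q>0$ the bound is summable in $n$, which proves (c) for $s=0$.

We show by induction that each piece $I$ of $\Omega_n$ has partners $I_s\subset W_s$, in the same cylinder, such that the curves $F^nI_s$ form a strip over the interval of $F^nI$. By (S2), its thickness is at most $\eta_n$. By (S1), the ends of its components and the level curves of $\phi\circ F$ move by $O(\eta_n)$. This is at most $\e_n/4$ if $c$ is small. So the level curves through the ends of the next pieces cross the whole strip inside the cell, and they bound the next partners. We record a consequence:
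\begin{equation}\label{margin}
\begin{gathered}
\text{at time $n$, each new partner stays at distance at least $\e_n/2$}\\
\text{from the ends of its component in }F^nI_s .
\end{gathered}
\end{equation}

Let $\Theta^{(n)}:I\to I_s$ be the map that preserves $\phi\circ F^n$. The partners are nested, disjoint at each stage, and shrink to points. Hence $\Theta^{(n)}$ converges on $\Omega$ to an injection $\Theta_s$ with image $\bigcap_n\Theta^{(n)}\Omega_n$. For $i\le n$, the points $F^ix$ and $F^i\Theta^{(n)}x$ are $O(\eta_i)$ apart. Together with (P4) and $\Lambda_a\ll1/\e_i$, this gives (a).

For $i<n$, these two points lie on graphs of bounded curvature, at distance $O(\eta_i)$ from each other over an interval of length at least $\e_i$. So the two slopes differ by at most $C'(\eta_i^{1/2}+\eta_i/\e_i)$. By the second derivative bound in (P4),
\[
|\log\Lambda(F^ix)-\log\Lambda(F^i\Theta^{(n)}x)|\le C'\e_i^{-2}\eta_i^{1/2}\le C'\lambda^{-i/4}.
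\]
Thus the Jacobians $J_n(x)=\Lambda^{(n)}(x)/\Lambda^{(n)}(\Theta^{(n)}x)$ are bounded above and below, and converge on $\Omega$ to a function $J$. For every piece $I$,
\[
|\Theta_s(\Omega\cap I)|=\lim_n\int_{\Omega_n\cap I}J_n=\int_{\Omega\cap I}J ,
\]
so $J$ is the Jacobian of $\Theta_s$. To compare $J(x)$ with $J(y)$, use distortion for the terms $i<n/2$ and the bound $C'\lambda^{-i/4}$ for the others. This proves (b).

Finally, consider the intervals left between the new pieces in $F^nI$. Each is either all of $F^nI$, or has length at least $\e_n$ and changes by at most $\e_n/2$ on passing to $F^nI_s$. Since $J_n$ is bounded above and below, (c) follows for all $s$.
\end{proof}

For ergodicity we need the loss to be linear in the thickness.

\begin{lemma}\label{sharp}
For every strip of thickness $\eta$ there are a set $\Omega'\subset W_0$ with $|W_0\setminus\Omega'|\ll\eta$, and nonsingular injections $\Theta_s:\Omega'\to W_s$, such that $x$ and $\Theta_sx$ are forward asymptotic under $T$.
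\end{lemma}

\begin{proof}
For each component of $W_0\cap X_a$, keep the part of its image that lies over the interval common to the images of all its continuations. An end of the image moves with speed $O(\eta\Lambda_a)$ times its cost. Pulling back divides lengths by about $\Lambda_a$. By (P5), integrated over $s$, the total length lost from $W_0$ is $O(\eta)$.

After a negligible shortening, the retained parts form strips, and we repeat the procedure. By (S2) and Lemma~\ref{growth}, the loss in $n_0$ steps is $\ll\sum_nZ_n(W_0)\eta_n\ll\eta$, uniformly in $n_0$. Now apply Lemma~\ref{hol} to each resulting strip with $\e=\eta_{n_0}/c$. The additional loss is $\ll Z_{n_0}(W_0)\,\eta_{n_0}^{1/4}$, which is less than $\eta$ for large $n_0$.
\end{proof}

\begin{proof}[Proof of part (a)]
Fix $d\ge1$ and a continuous function on $M$. Let $v^*$ be the upper limit of its forward Birkhoff averages under $T^d$, and put $U=(v^*,v^*\circ T,\dots,v^*\circ T^{d-1})$. Then $U\circ T$ is a cyclic shift of $U$. The maps of Lemma~\ref{sharp} preserve $U$, and $U$ agrees almost everywhere with its backward analogue. We must show that $U$ is almost everywhere constant on $M$.

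\emph{Local step.} Fix a large $m$. Let $x$ lie in an $m$-cylinder, and let $\Lambda\gg\lambda^m$ be the size of the expansion of $F^m$ at $x$. For $z$ near $x$ and small $t$, let $S$ be the segment of length $t$ centred at $z$ and parallel to $\ker d_x(\phi\circ F^m)$. It is standard for $F^{-1}$. Apply Lemma~\ref{sharp} for $F^{-1}$ to the vertical translates of $S$ by at most $c_0t$, with $c_0$ a small constant. We get a set of positive measure of \emph{leaves} $\{\Theta_sy:0\le s\le1\}$ crossing this parallelogram.

Each leaf is a standard curve for $F$. Indeed, for large $n$, its $n$th preimage lies in a strip of thickness $O(\lambda^{-n})$ that extends a distance $\gg\lambda^{-n/8}$ on both sides. A straight segment of slope $-L$ crosses that strip. The $F^n$-images of these crossings are standard curves converging to the leaf.

The backward analogue of $U$ is constant on each leaf. By nonsingularity and Fubini's theorem, there is a leaf on which $U$ is almost everywhere constant. Let $W'$ be its image under $F^m$.

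By area preservation, $D_xF^m$ maps all non-stable directions to within $O(\Lambda^{-2})$ of one slope $s^*$, and contracts the direction of $S$ by about $\Lambda$. On a small neighbourhood of $x$, the map $F^m$ is as close to affine as we like. Hence, for some $t'\asymp\Lambda t$, the curve $W'$ contains a graph within $O(\Lambda^{-2}t')$ of the segment of slope $s^*$ and length $t'$ centred at $F^mz$.

Consider the parallelogram of vertical translates of this last segment by at most $c_1t'$. Apply Lemma~\ref{sharp} to each translate and $W'$. If $c_1$ is small and $m$ is large, both independently of $x$, then $U$ takes a single value on nine tenths of the parallelogram. By overlap, this value does not change when $z$ and $t$ vary continuously. Lebesgue's density theorem shows that $U$ is almost everywhere constant near $F^mx$, and hence near $x$.

\emph{Charts.} A point that lies neither in an $m$-cylinder nor in the image of one lies, by (P3), on a stable and on a non-stable curve from two countable families. Such points form a countable set, which cannot disconnect a chart. So $U$ is almost everywhere constant on each chart. For the cardioid, the only chart is $X$ itself.

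\emph{Global step.} For the other tables, the value of $U$ on a non-internal flight is determined by the arc where the flight starts. By time reversal, it is also determined by the arc where the flight ends.

Remove from $Q$ the regions cut off by the chords of the focusing arcs and of the wedges. What remains is connected, and the flights passing through it are the non-internal ones. Rotate a flight about a typical point of this domain. Its two ends never change arcs simultaneously, so $U$ has the same value on all flights through that point. This value is locally constant in the point. Hence $U$ is constant on $X$.

In all cases, $R$ takes two consecutive values by (P6). So this constant is invariant under the cyclic shift, and $U$ is constant on $M$.
\end{proof}

\begin{proof}[Proof of part (b)]
We adapt Young's construction \cite{Y98}. For a family of disjoint intervals $I$ in a standard curve, each contained in an $n$-component, define
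\[
m=\sum|I|,\qquad z=\sum|I|\,|F^nI|^{-q},
\]
with $q$ from Lemma~\ref{hol}. Replace each $I$ by one subinterval of each of its $(n+N)$-components. By distortion, Jensen's inequality and Lemma~\ref{growth}, the new value of $z$ is at most
\begin{equation}\label{zstep}
C\sum_I|I|\left(\frac{Z_N(F^nI)}{|F^nI|}\right)^q\le C_1\vartheta^{qN}z+C_1m ,
\end{equation}
where $C_1$ does not depend on $N$. Fix $\delta_1>0$ with $\delta_1^q=1/(16C_1)$, and then $\e$ so small that $|W\setminus\Omega|\le\delta_1/6$ in Lemma~\ref{hol}.

By the Arzel\`a-Ascoli theorem there are finitely many compact standard curves $W^j$ of length $\delta_1/3$ with the following property. Every standard curve of length at least $\delta_1$ contains a graph $W'$ that is joined to some $W^j$ by a strip of thickness at most $c\e$. Let $\Omega^j\subset W^j$ be the sets of Lemma~\ref{hol}. Then $W'$ contains a \emph{copy} $\Theta_1\Omega^j$ of $\Omega^j$.

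\emph{Returns.} Fix one of the curves $W^j$, with its sets $\Omega_n$. At times $kN$ we keep a family of \emph{active} intervals inside the pieces of $\Omega_{kN}$, starting with $W^j$ at time $0$. For $k\ge1$, whenever an active $I$ has $|F^{kN}I|\ge\delta_1$, choose a copy in $F^{kN}I$ and declare that its preimage \emph{returns}. Intersect the remaining intervals with the pieces of $\Omega_{(k+1)N}$ to obtain the next active family.

Take $N$ so large that $\e_{N+i}\le\e_i/2$. Then \eqref{margin} shows, by induction on $i$, that each partner of stage $i$ used to define the copy pulls back into a piece of $\Omega_{kN+i}$. In particular, every returning set is contained in $\Omega^j$.

Let $m_k,z_k$ belong to the active family at time $kN$, before the returns. Intervals whose images are shorter than $\delta_1$ have total length at most $\delta_1^qz_k$. Each of the other intervals loses at least a fixed proportion $c_*\in(0,1)$ of its length. By Lemma~\ref{hol}(c), the returns increase $z$ by at most $C_*m_k$. Neither $c_*$ nor $C_*$ depends on $N$. For large $N$, \eqref{zstep} gives
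\[
m_{k+1}\le(1-c_*)m_k+c_*\delta_1^qz_k,\qquad z_{k+1}\le2C_1m_k+\tfrac14z_k .
\]
The matrix of this system maps $(1,4C_1)$ to $(1-\frac34c_*,3C_1)$, which is smaller in both coordinates. So $m_k$ decays exponentially.

Thus each $\Omega^j$ is partitioned, up to a null set, into returning sets, and the return time has an exponential tail. On a returning set, the return followed by $\Theta_1^{-1}$ is a bijection onto some $\Omega^{j'}$. Points that share their first $n$ returning sets lie in one piece of $\Omega_n$, by the inclusion above. Distortion and Lemma~\ref{hol}(b) therefore show that this map is Gibbs-Markov, with finitely many images.

Choose $j$ in a closed communicating class and take the first return to $\Omega^j$. By bounded distortion, the number of steps has an exponential tail, and so does the total number $r$ of iterates of $F$. We obtain a full-branch Gibbs-Markov map on $\Omega^j$. Let $\mathcal I$ label its branches, and let $\nu$ be the natural extension of its invariant measure. Let $h$ be the sum of the $r$ values of $R$ along a branch.

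\emph{The projection.} For $\omega\in\mathcal I^{\mathbb Z}$, let $x_k\in\Omega^j$ be the point with future $\omega_{-k},\omega_{-k+1},\dots$. Let $y_k$ be its image under $F$ after the time taken by its first $k$ returns. The first return takes $x_{k+1}$ to a holonomy image of $x_k$. By Lemma~\ref{hol}(a), the forward orbits of $y_k$ and $y_{k+1}$ stay $O(\vartheta^k)$-close, both in $X$ and in $M$. Define $\hat\pi(\omega,i)=\lim_kF^iy_k\in\overline X$ for $0\le i<r(\omega_0)$.

Let $\hat\nu$ be the image under $\hat\pi$ of the invariant measure on the tower of height $r$. For almost every $x\in\Omega^j$, the $F$-orbit of $x$ is asymptotic to the projection of a typical tower orbit. So it equidistributes to $\hat\nu$. The same holds for the holonomy images of these points on small vertical translates of $W^j$, and these fill a set of positive area. Since $F$ is ergodic by part (a), $\hat\nu=\hat\mu$.

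Cell boundaries are null sets, so $\hat\pi$ is almost everywhere a semiconjugacy. By Kac's formula, $\pi(\omega,l)=T^l\hat\pi(\omega,0)$ is a measure-preserving semiconjugacy from the tower of height $h$ to $T$.

Finally, suppose that $\omega$ and $\omega'$ agree for $|i|\le k$. Then $x_k$ and $x_k'$ lie in one piece throughout $2k+1$ returns. By expansion and (P4), the orbits of $y_k$ and $y'_k$ are $O(\lambda^{-k})$-close in $M$ during the block $\omega_0$. This gives the required H\"older bound on $\pi$.
\end{proof}

\begin{proof}[Proof of part (c)]
As in \cite{CZ08,BK}, we show that long series rarely cluster. Foliate the charts by segments of slope $-L$. By (P6), the segments that meet $\{R>n\}$ have transverse measure $O(n^{-\beta})$. On each of them, apply the second estimate displayed in (P6) at time $j$, Lemma~\ref{growth} to the intermediate steps, and the first estimate to the first step. Uniformly in $j\ge1$, we get
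\begin{equation}\label{cluster}
\hat\mu(R>n,\ R\circ F^j>n)\ll n^{-\beta}\,n^{-\beta}\,n^{\beta-3}\le n^{-15/4}.
\end{equation}

Write $h=R_0+\dots+R_{r-1}$ for the sum along a branch, and $\bar r=\int r\,d\nu$. Since $\hat\pi$ preserves measure,
\[
\int\#\{i:R_i>n\}\,d\nu=\bar r\,\hat\mu(R>n)=\bar h\,\mu(\M\cap\{R>n\})\sim2\bar h\K n^{-3}.
\]
Choose $b=C\log n$ with $\int r1_{\{r>b\}}d\nu\le n^{-4}$. Consider the event that $r\le b$ and two of the $R_i$ exceed $n^{9/10}$. By \eqref{cluster}, it has measure $O(b\,n^{-27/8})$. It therefore contributes $o(n^{-3})$ to the integral above.

Outside this event and $\{r>b\}$, at most one $R_i$ exceeds $n^{9/10}$, and $\max R_i\le h\le\max R_i+bn^{9/10}$. Since $bn^{9/10}=o(n)$, the claim follows.
\end{proof}

\section{Corollaries and applications}\label{s:cor}

We quote three results. Consider a tower with $\gcd h=1$ and $\nu(h>n)\ll n^{-3}$, and observables $v,w$ that are Lipschitz on each level for the metric $\vartheta^s$.
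\begin{itemize}
\item[(T1)] Correlations are $O(\|v\|\|w\|n^{-2})$ \cite[Theorem 2.10]{KKM}.
\item[(T2)] Suppose that $v,w$ are supported on a set of levels that contains the base and depends only on $\omega_0$, and whose cardinality has an exponential tail. Then their correlation equals
\[
\bar h^{-1}\sum_{j>n}\nu(h>j)\int v\int w+O(n^{-3}\log n)
\]
\cite[Theorem 7.4 and Proposition 3.2]{BMT}.
\item[(T3)] Centred Birkhoff sums satisfy the almost sure invariance principle with error $o(n^{1/3}(\log n)^{1/3+\e})$ for every $\e>0$ \cite[Theorem 3.1]{CDKM}.
\end{itemize}

Our tower may have $d=\gcd h>1$. The levels divisible by $d$ form a tower of height $h/d$ for $T^d$. Its invariant measure projects to a $T^d$-invariant measure that is absolutely continuous with respect to $\mu$. By Theorem~\ref{main}(a), that measure is $\mu$. We apply (T1)-(T3) on this reduced tower.

\subsection{Decay of correlations}

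Let $C_T(v,w,n)=\int v\cdot w\circ T^n\,d\mu-\int v\,d\mu\int w\,d\mu$.

\begin{theorem}\label{corr}
Let $Q$ be as in Theorem~\ref{main}, and let $v,w$ be H\"older on $M$.
\begin{itemize}
\item[(a)] We have $|C_T(v,w,n)|\ll\|v\|\|w\|\,n^{-2}$, with the H\"older norms.
\item[(b)] If $v,w$ vanish near the tangential collisions with the focusing arcs, then \eqref{K} holds. If also $\int v\,d\mu=0$, then $C_T(v,w,n)\ll n^{-3}\log n$.
\end{itemize}
\end{theorem}

\begin{proof}
Write $n=kd+i$ with $0\le i<d$. The lifts of $v$ and $w\circ T^i$ are Lipschitz for a suitable $\vartheta$, so (T1) gives (a).

In case (b), $v$ and $w$ are supported on series of bounded length, because long series are nearly tangential (Appendix~\ref{a:gallery}). The two lifts are thus supported within a bounded number of levels of $\pi^{-1}\M$, that is, on $O(r)$ levels of each column. So (T2) applies. By Theorem~\ref{main}(c), its coefficient is
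\[
\frac d{\bar h}\sum_{j>k}\nu(h>jd)\sim\K n^{-2}.\qedhere
\]
\end{proof}

\subsection{Almost sure invariance principle}

\begin{theorem}\label{asip}
Let $Q$ be as in Theorem~\ref{main}, and let $v$ be H\"older with $\int v\,d\mu=0$. The sums $S_n=\sum_{j<n}v\circ T^j$ can be realized on one probability space with a Brownian motion $B_t$ of variance $\sum_{j\in\mathbb Z}C_T(v,v,|j|)$, in such a way that, for any given $\e>0$,
\[
S_n=B_n+o\big(n^{1/3}(\log n)^{1/3+\e}\big)\qquad\text{almost surely.}
\]
In particular, the central limit theorem and the law of the iterated logarithm hold.
\end{theorem}

\begin{proof}
Apply (T3) to $\sum_{i<d}v\circ T^i$, and rescale time by $d$. Rounding $n$ to a multiple of $d$ changes $S_n$ by $O(1)$ and $B_n$ by $O(\sqrt{\log n})$. Theorem~\ref{corr}(a) identifies the variance.
\end{proof}

\section{Examples}\label{s:ex}

\begin{example}\textbf{The cardioid}

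Here $|\partial Q|=8$ and $\Lz=\int\rho^{1/3}d\psi=3(4/3)^{1/3}\int_0^\pi(\sin t)^{1/3}dt$. Theorems~\ref{corr} and~\ref{asip} hold with
\[
\K=\frac3{16}\left(\frac{\sqrt\pi\,\Gamma(2/3)}{\Gamma(7/6)}\right)^3\approx3.25 .
\]
\end{example}

\begin{example}\textbf{Wojtkowski's tables}

Suppose that $d^2\rho/ds^2\le0$ on each focusing arc, as on arcs of cycloids, epicycloids and logarithmic spirals. Wojtkowski \cite{Wo} showed that each chord of such an arc has length at least the sum of the values of $\rho\sin\theta$ at its ends. By \eqref{mirror} below, (C2) holds with $\ell=\rho\sin\theta$. Condition (C3) is then the strict form of his condition for hyperbolicity.

For circular arcs, (C3) holds if each closed disc meets $\partial Q$ only in its arc and the angles at the ends of the arc exceed $\pi$. Indeed, every segment in (C3) then has $\tau\ge2\max(\ell^+,\ell^-)$, with $\tau$ bounded below, and it cannot be a common chord of the two circles. Compactness gives \eqref{gap}.
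\end{example}

\begin{example}\textbf{Arbitrary absolutely focusing arcs}

Suppose that an arc turns by less than $\pi$, and that in every passage a parallel beam focuses between consecutive collisions and after the last one. This is absolute focusing in the sense of \cite{Do,Bu92}. By \cite{Do}, it holds for every sufficiently short arc of a smooth curve with positive curvature. Such an arc satisfies (C2) with a large constant $\ell$. For passages of bounded length this follows by compactness, and for long passages it follows from Appendix~\ref{a:gallery}.

Every such arc is a wall of a table satisfying (C1)-(C3). Take a very large triangle with dispersing sides, and replace a small part in the middle of one side by the arc, bulging outwards. The adjacent walls lie behind the chord of the arc and are not visible from it. All other walls are far away. Thus Theorems~\ref{corr} and~\ref{asip} apply.
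\end{example}

\appendix
\section{Appendix: proof of Proposition~\ref{props}}

\subsection{A single reflection}

Put $f=\frac12\rho\sin\theta$. The incoming and outgoing directions are $\phi^\pm=\psi\pm\theta$, with unit vectors $e^\pm$. Differentiating the definition of $p$ gives
\[
dp^\pm=\langle q,e^\pm\rangle\,d\phi^\pm\pm f\,(d\phi^-+d\phi^+).
\]
So reflections preserve $dp\wedge d\phi=\sin\theta\,ds\wedge d\theta$. The slope of a beam is the position of its focal point along the line. With the signed expansion $\Lambda=d\phi^+/d\phi^-$,
\begin{equation}\label{mirror}
l^-=f(1+\Lambda),\qquad l^+=f(1+\Lambda^{-1}).
\end{equation}
At a dispersing collision, $l^->0$ implies $\Lambda<-1$ and $l^+<0$. At a focusing collision, $l^->2f$ implies $\Lambda>1$ and $0<l^+<2f$. In both cases $d\psi\ne0$ and $d\theta\ne0$.

Now differentiate \eqref{mirror}, using $l^-=\langle q,e^-\rangle-H'$ and $\tilde H'=\langle q,e^+\rangle+l^+$. For $|\Lambda|\ge1$ and $\zeta=|q|+|\rho|+\sin\theta$, we obtain
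\begin{equation}\label{second}
\tilde H''=H''\Lambda^{-3}+O(\zeta),\qquad
\big|d\log|\Lambda|\big|\ll\frac{\zeta+|H''|\Lambda^{-2}}{|f|}\,|d\phi^+| .
\end{equation}

Consider a chord of the cardioid from $\psi_0$ to $\psi_1$. Put $z_j=e^{2i\psi_j/3}$ and $\bar z=(z_0+z_1)/2$. Since $q_j=z_j-(z_j^2+1)/2$, we have
\[
q_1-q_0=(z_1-z_0)(1-\bar z),\qquad q_1'-q_0'=\tfrac{2i}3(z_1-z_0)(1-2\bar z),
\]
where $q'=dq/d\psi$. It follows that
\begin{equation}\label{card}
\tau(\tau-2f_0-2f_1)=\tau^2+\operatorname{Im}\big[(q_1-q_0)\overline{(q_1'-q_0')}\big]
=\tfrac43\sin^4\frac{\psi_1-\psi_0}3 .
\end{equation}
So $\tau>2f_0+2f_1$ on every chord. By \eqref{mirror}, the condition $l^->2f$ propagates from one collision to the next.

The two sides of the cusp do not see each other. Hence non-internal flights of the cardioid satisfy \eqref{gap} for a small $\delta$. After decreasing $\delta$, the same holds for the other tables. Indeed, a flight between two different non-focusing mirrors has length bounded below.

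\subsection{Whispering galleries}\label{a:gallery}

Number the collisions of a series $1,\dots,k$. Let $\phi_0$ be the incoming direction, $\phi_j$ the direction after the $j$th collision, and $\Lambda_j=d\phi_j/d\phi_{j-1}$. We consider graphs with $l_1^--\ell_1^-\ge\delta$ and bounded $H''$. The bounds on ratios of first derivatives need no assumption on $H''$, and extend to parallel beams by taking limits.

Suppose that the series slides along a focusing arc in the direction of increasing $\psi$. The other direction is symmetric. Then
\begin{equation}\label{chord}
\psi_{j+1}=\psi_j+\theta_j+\theta_{j+1},\qquad
\int_{\psi_j}^{\psi_{j+1}}\rho(\psi)\sin(\psi-\phi_j)\,d\psi=0 .
\end{equation}
For small $\theta_j$ this gives $\psi_{j\pm1}=\psi_j\pm2\theta_j-\frac{2\rho'}{3\rho}\theta_j^2+O(\theta_j^3)$. These are the values of one smooth function at $\pm\theta_j$. In this subsection let $x=\int\rho^{1/3}d\psi$ be Lazutkin's coordinate, and put $y_j=x_j-x_{j-1}$. The quadratic terms cancel in $x_{j\pm1}-x_j$. Hence
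\begin{equation}\label{laz}
y_j=2\rho_j^{1/3}\theta_j+O(\theta_j^3),\qquad y_{j+1}=y_j+E(x_j,y_j),
\end{equation}
where $E/y^4$ is smooth.

\medskip\noindent
\textbf{Arcs satisfying (C1).} The normals of the arc have a uniformly positive component along a fixed vector. Each collision increases this component of the velocity by $\gg\sin\theta_j$. Hence $\sum\sin\theta_j\ll1$, and a long series contains a small angle.

Conversely, suppose that one angle is small. By \eqref{laz}, $y_j=y(1+O(y^2))$ along the whole series, for some $y$. The series then runs from one end of the arc to the other, and $k\sim\Lz/y$.

Let dots denote derivatives with respect to $\phi_1$. By \eqref{mirror} and \eqref{second},
\[
\Lambda_1\asymp k,\qquad \dot\phi_0=O(1/k),\qquad \ddot\phi_0=O(1).
\]
So $\dot\psi_1$ and $\dot\theta_1$ both equal $\frac12+O(1/k)$. Differentiating \eqref{laz},
\[
\dot y_{j+1}-\dot y_j=O(k^{-4})\dot x_j+O(k^{-3})\dot y_j .
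\]
Induction gives $\dot y_j=\dot y_2+O(k^{-2})\asymp1$ and $\dot x_j\asymp j$. The second derivatives satisfy the same equation with an additional term $O(k^{-2})$, and with bounded initial values. Thus $\ddot y_j=O(1)$ and $\ddot x_j=O(k)$.

The outgoing line and the angle $\theta_j$ are smooth functions of $(x_j,y_j)$. We conclude that $\dot\phi_j\asymp\dot\psi_j\asymp j$. In particular, every $\Lambda_j$ is bounded below by a positive constant, so the beam focuses between collisions and within $O(1/k)$ after the last one. For the whole series, using \eqref{second} at the first collision,
\begin{equation}\label{smoothgal}
\Lambda\asymp k^2,\qquad \tilde H''=O(1),\qquad |d\log\Lambda|\ll|d\phi_k| .
\end{equation}

\medskip\noindent
\textbf{The cardioid.} The origin is at the cusp. Let $t=\min(\psi,3\pi-\psi)$, so that $\rho\asymp t$ and $|q|\asymp t^2$. Put $n_j=t_j/\theta_j$.

By \eqref{chord}, consecutive angles are comparable, and they decrease as the series moves away from the cusp. So $n_j$ increases by at least $2$ at each step away from the cusp. Fix a large constant $A$, and take $\psi_*$ small in terms of $A$. The indices with $n_j\ge A$ form a range $j_0\le j\le j_1$, and only boundedly many collisions lie outside it.

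After rescaling $\psi$, $\theta$ and $\rho$ by $t$, equation \eqref{chord} is uniformly smooth. In this range we therefore have
\begin{equation}\label{Ebound}
|\partial_x^i\partial_y^lE|\ll y_j^{1-i-l}\,n_j^{-3-i}\qquad(i+l\le2).
\end{equation}
Since $\sum n_j^{-3}\ll A^{-2}$, all these $y_j$ are comparable. It follows that a series is long exactly when it contains a very small angle. It then begins and ends near the cusp, and $k\sim\Lz/y$, where $y$ is the value of $y_j$ in the middle.

For such a series, $n_j\asymp\min(j,k+1-j)$ on the range. Outside the range, $\theta_j\asymp\theta_*:=k^{-3/4}$. There also $t_j\asymp\theta_*$, except that $t_1$ and $t_k$ may be smaller.

\emph{The first collisions.} We have $\Lambda_1\asymp1/(t_1\theta_*)$. For $2\le j\le j_0$ we have $1<\Lambda_j\ll1$, since $l_j^-$ is less than the length of the preceding flight. By \eqref{second}, with $\zeta\ll\theta_*$, the outgoing graphs up to $j_0$ have $H''=O(\theta_*)$. Moreover,
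\[
|d\log\Lambda_1|\ll|d\phi_1|/t_1,\qquad |d\log\Lambda_j|\ll|d\phi_j|/\theta_*\quad(2\le j\le j_0).
\]

\emph{The range $j_0\le j\le j_1$.} Measure $x_j$ and $y_j$ in units of $y$, and let dots denote derivatives with respect to $x_{j_0}$. The preceding bounds give $\ddot y_{j_0}=O(1)$.

All $\Lambda_j$ exceed $1$, so $\dot\psi_j$ is positive and increasing in $j$. Therefore $b=\dot y_{j_0}$ satisfies
\[
1\ge b\ge1-(\rho_{j_0-1}/\rho_{j_0})^{1/3}\ge c/n_{j_0},
\]
with $c$ independent of $A$. Put $\xi_j=1+b(j-j_0)$. For $j_0\le i<j\le j_1$ we have
\begin{equation}\label{key}
(j-i)\,\xi_i\ll n_i\,\xi_j ,
\end{equation}
with a constant independent of $A$. Indeed, in the first half of the arc $\xi_i\ll bn_i$ and $b(j-i)\le\xi_j$. In the second half $j-i\ll n_i$ and $\xi_i\le\xi_j$.

By \eqref{Ebound}, the linearized equation is
\[
\dot y_{j+1}-\dot y_j=O(n_j^{-4})\dot x_j+O(n_j^{-3})\dot y_j .
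\]
Suppose inductively that $|\dot x_i|\le2\xi_i$ for $i<j$. Summing twice and using \eqref{key}, we get
\[
|\dot x_j-\xi_j|\ll\sum_{i<j}(j-i)(n_i^{-4}\xi_i+n_i^{-3}b)\ll A^{-2}\xi_j .
\]
This closes the induction if $A$ is large. With $A$ now fixed, $\dot x_j\asymp\xi_j\asymp j$ and $|\dot y_j|\ll\xi_j/n_j$. The same induction shows that a unit impulse in $\dot y$ at time $i$ changes $\dot x_j$ by $O(j-i)$.

By \eqref{Ebound}, the second derivatives satisfy the linearized equation with an additional term $O(n_i^{-5}\xi_i^2)$ at time $i$. Using \eqref{key} again,
\[
|\ddot x_j|\ll\xi_j+\sum_{i<j}(j-i)\,n_i^{-5}\xi_i^2\ll\xi_j^2 .
\]
Thus $y_{j_1}$ is a $C^2$-bounded function of $x_{j_1}$. We return to the original units, in which angles near the cusp have size $\theta_*$ and $p$ has size $\theta_*^3$. The graph leaving collision $j_1$ has $H''=O(\theta_*)$. The expansion $d\phi_{j_1}/d\phi_1$ is comparable to $k$, and its logarithm has differential $O(|d\phi_{j_1}|/\theta_*)$.

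\emph{The last collisions.} These are treated like the first ones, by \eqref{second}. The last internal flight has length $\asymp\theta_*^2$, and by \eqref{card} so does its excess over $2f_{k-1}+2f_k$. Hence $\Lambda_k\asymp\theta_*/t_k$. Altogether,
\begin{equation}\label{cardgal}
\Lambda\asymp\frac k{t_1t_k},\qquad \tilde H''=O(1),\qquad
|d\log\Lambda|\ll\frac{|d\phi_1|}{t_1}+\frac{|d\phi_k|}{t_k},\qquad t_1,t_k\ll k^{-3/4}.
\end{equation}

For bounded $k$, all the numbers $\sin\theta_j$, and all the intermediate $t_j$, are bounded below. Then \eqref{cardgal} follows directly from \eqref{mirror}, \eqref{second} and \eqref{card}, except that $\Lambda\asymp1/t_1$ when $k=1$.

\subsection{Cells, cones and singularities}

\textbf{Charts.} For fixed $\phi$, the coordinate $p$ of a line leaving an arc is strictly monotone in $\psi$. So the starting point is continuous on $\overline X$. If two parallel rays from an arc miss its mirror, then so do the rays between them. In the cardioid this holds because the direction of the chord from $\psi$ to $\psi\pm\psi_*$, or to the cusp if that is closer, increases with $\psi$.

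The boundary of a chart consists of lines through an endpoint, lines tangent to an arc, or these chords. All of these form $C^1$ graphs of bounded slope. Hence the charts have the form stated in (P1). Let $\sigma$ be the position of the starting point along the line, plus $\ell^+$.

\medskip\noindent
\textbf{Wedges.} Let $\gamma<\pi$ be the angle of a wedge, and let $\gamma'$ be the total turning of its two arcs. Measure angles of incidence from the direction that points to the corner. Each internal flight increases this angle by the angle between the two tangent lines, which lies in $[\gamma,\gamma+\gamma']$.

The increase over $j$ flights is less than $\pi$, so $j\gamma<\pi$. If the wedge is short, the increase is therefore bounded away from $0$ and from $\pi$. Thus a series in a wedge has boundedly many collisions, and at most one of them is nearly tangential.

\medskip\noindent
\textbf{Symbols.} The \emph{index} of a number $u>0$ is the integer part of $u^{-1/2}$. The symbol of $x\in X$ records:
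\begin{itemize}
\item the chart of $x$ and the sequence of arcs hit in the next series;
\item the index of $\min(\theta,\pi-\theta)$ at each dispersing collision;
\item in the cardioid, the indices of $t_1$ and $t_k$.
\end{itemize}
A cell consists of the points with a given symbol. We require that the incoming flight and the series avoid corners, tangencies and thresholds of the indices, and that the outgoing line belongs to $X$.

On a cell all the numbers $|f_j|$ are bounded below. Extending the arcs slightly, we can thus reflect every line near $\overline{X_a}$ in the prescribed arcs. This defines $F_a$ and completes (P1).

\medskip\noindent
\textbf{Cones.} Follow a limit of actual trajectories with given symbols. Call any point where it meets $\partial Q$ a \emph{contact}. Consider a beam with $l^->\ell^-$ at the first collision. We claim that it leaves each series with $l^+\le\ell^+$, and that from the first collision on it never focuses at a contact.

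On a dispersing mirror or a wedge, the beam keeps diverging, by \eqref{mirror}. On a focusing arc, (C2) gives $0<l^+\le\ell^+$ and excludes focusing at the collisions. Suppose that the outgoing ray touches an endpoint of the same arc. Reflecting there, and continuing, gives a longer passage, so (C2) excludes focusing at that endpoint too. At any other contact the ray arrives on the inner side of another arc. By \eqref{gap}, this contact lies beyond the focal point. Moreover, $l^->\ell^-$ at the start of the next series. In the cardioid, \eqref{card} gives the same conclusions. This proves the claim.

By \eqref{gap}, a non-stable beam has $l^-\ge\ell^-+\delta$ at the first collision. The claim gives (P2), since the outgoing focal point is at a bounded distance.

\medskip\noindent
\textbf{Singularities.} Near $x\in\overline{X_a}$, the extended trajectory is an actual one with symbol $a$ exactly when two things happen. Each reflection must fall in the prescribed range, and each segment must pass on the correct side of the contacts of the limit trajectory. The latter is expressed by comparing $p$ with the support function of a short arc at the contact, which is $C^1$.

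This gives finitely many inequalities. The zero direction of each is a beam of one of three kinds:
\begin{itemize}
\item a beam focused at a contact;
\item a beam with $d\theta_j=0$ at a dispersing collision;
\item in the cardioid, a beam with $d(\psi_{j+1}-\psi_j)=0$ on a chord with $|\psi_{j+1}-\psi_j|=\psi_*$.
\end{itemize}
From the first collision on, a non-stable beam is of none of these kinds. This follows from the claim and \eqref{mirror}. For the third kind, note that $d\psi_j$ has constant sign and grows strictly along the series.

It remains to consider the incoming flight. An inequality there either defines $X$ or concerns an obstacle that rays of $X$ can hit. By \eqref{gap}, such an obstacle has position at least $\sigma+2\delta$, so its zero direction is stable. This proves (P3)(i).

A stable beam leaving a series, once reversed, has $l^->\ell^-$. So we can apply the claim backwards in time. Starting from the end of the series $a$, it covers every inequality except those that place the outgoing line in $X$. This is (ii). Starting from the end of the next series, it covers all of them, which is (iii).

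Finally, a point outside the cells has a first singular event in its future. A point outside their images has a last one in its past. The same two arguments show that the corresponding curves are stable and non-stable, respectively. This completes (P3).

\subsection{Regularity and long series}

\textbf{Proof of (P4).} Consider a dispersing mirror or a wedge. By \eqref{mirror}, $l^-\asymp1$ up to and including the nearly tangential collision, if there is one. Let $i$ be its index. The other collisions expand by bounded factors, so $\Lambda\asymp i^2$. By \eqref{second}, $|d\log\Lambda|\ll i^2|d\phi_k|$. The angle of that collision varies by $O(i^{-3})$ in a cell, and hence so does $\phi_k$. This gives the distortion bound with exponent $1/3$.

Series of bounded length on arcs satisfying (C1) and (C2) form finitely many cells, and compactness applies to them. Long series are covered by \eqref{smoothgal}. For the cardioid we use \eqref{cardgal}. In a cell, $\phi_1$ varies by $O(t_1^{3/2})$ and $\phi_k$ by $O(t_k^{3/2})$, which again gives the exponent $1/3$.

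The sum $\sum\Lambda_a^{-3/4}$ converges. For the cardioid its main part is
\[
\sum_kk^{-3/4}\Big(\sum_{i\gg k^{3/8}}i^{-3/2}\Big)^2\ll\sum_kk^{-9/8}.
\]
For the other tables it is bounded by $C\sum i^{-3/2}$.

For an area-preserving map, $\tilde H''-H''\Lambda^{-3}$, with the signed $\Lambda$, depends only on the point and the slope. Evaluating it on straight segments gives the curvature inequality. On such segments we have shown that $|d\log\Lambda|\ll\Lambda_a|d\phi_k|$. Polarization over the admissible slopes then gives $\|D^2(\phi\circ F)\|\ll\Lambda_a^3$.

In all cases, non-stable beams satisfy
\begin{equation}\label{maxp}
|d\phi_j|\ll|d\phi_k|\qquad(0\le j\le k).
\end{equation}
Since $\psi_j$ and $\theta_j$ are linear in $\phi_{j-1}$ and $\phi_j$, this bounds the derivatives of the collisions by $O(\Lambda_a)$.

We now count the cuts of an admissible graph. Its rays diverge before they reach any obstacle, with the focal point at least $\delta$ away. So the rays that meet a given corner, or touch a given arc, are uniformly separated. There are thus boundedly many intervals on which the first collision is continuous. The same bound holds for the later collisions in a wedge, because a diverging beam of angular width less than $\pi$ consists of disjoint rays.

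On each of these intervals the dispersing angles are monotone. In a long gallery, and in any series of the cardioid, the positions $\psi_j$ are monotone in a common direction. In the cardioid the steps $\psi_{j+1}-\psi_j$ are monotone too. Hence the length $k$ is monotone, and so are $\psi_1$ and $\psi_k$ for fixed $k$. The remaining cells are finitely many, and (P3) with compactness applies to them. So each cell is met boundedly many times.

\medskip\noindent
\textbf{Proof of (P5).} Every cost is bounded, since $|d(\phi\circ F)|\ll\Lambda_a$. By the count above, all but boundedly many ends are index thresholds or ends of long galleries. Each of these lies on a curve $\{c=0\}$, where $c$ is a uniformly Lipschitz function of one collision.

Applying \eqref{maxp} backwards in time shows that $|dc|\ll|d\phi|$ along the level curves of $\phi\circ F$. Decompose the tangent of $\{c=0\}$ along such a level curve and along $W$. This shows that the cost is $O(1/D)$, where $D=|dc/d\phi|$ along $W$. There are three cases.
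\begin{itemize}
\item At a threshold of large index $i$ for a dispersing angle, or for $t_1$, we have $D\gg i^2$. Each such threshold is crossed boundedly many times.
\item At a threshold for $t_k$ we have $D\asymp\Lambda_a$.
\item At the end of a long gallery we also have $D\asymp\Lambda_a$. On a smooth arc, $c$ is given by $\psi_k$ or by the virtual next position $\psi_{k+1}$. In the cardioid, $c$ is the difference between $\phi_k$ and the direction of the chord to the cusp. That direction has derivative close to $2/3$ in $\psi_k$, while $|d\psi_k|\le|d\phi_k|$.
\end{itemize}
The costs are therefore summable.

\medskip\noindent
\textbf{Proof of (P6).} By \eqref{laz}, the measure $\mu$ is $(1+o(1))\,y\,dy\,dx/(8|\partial Q|)$ near tangency. A long series has exactly one first collision beyond the middle of the arc. For given $y$, its position ranges over an $x$-interval of length $y$. Since $k\sim\Lz/y$ and there are two directions of sliding,
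\[
\mu(\M\cap\{R>n\})\sim\sum_\Gamma\frac2{8|\partial Q|}\int_0^{\Lz_\Gamma/n}y^2\,dy=\frac{2\K}{n^3}.
\]
Moving the last collision of a long series past the end of the arc changes $R$ by one.

If $R>n$, the incoming line is within $O(n^{-\beta})$ of the tangent line at an end of a focusing arc. The sum of $\Lambda_a^{-1}$ over these cells is $\ll\sum_{k>n}k^{-2}$ by \eqref{smoothgal}. In the cardioid it is $\ll\sum_{k>n}k^{-1}(k^{-3/8})^2$ by \eqref{cardgal}. In both cases this is $O(n^{-\beta})$.

Finally, on $W\cap\{R>n\}$ the direction $\phi_1$ ranges, with bounded multiplicity, over a set of length $O(n^{-\beta})$. The first collision expands by $\gg n$ on a smooth arc, and by $\gg n^{3/2}$ in the cardioid. Hence $|W\cap\{R>n\}|\ll n^{\beta-3}$. This completes the proof of Proposition~\ref{props}.\qed

\end{document}
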